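# The Eyring–Kramers law for non-linear stochastic wave equations in one and two dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

This article determines the exact rate of convergence to equilibrium, at low temperature, of infinite-dimensional Langevin dynamics with a double-well energy. The equations are damped wave equations with polynomial non-linearity and space-time white noise on a torus of dimension one or two. In dimension two they are the Wick renormalized hyperbolic $P(\Phi)_2$ models. We show that the generator has exactly one non-zero eigenvalue near the origin, that this eigenvalue is real, and that it governs the decay of the semigroup. Its asymptotics, including the prefactor, are given by the formula of Kramers and Langer with renormalized determinants. Saddles may be non-constant and may form manifolds. The proof combines functional inequalities that are uniform in the temperature and the ultraviolet cutoff with a Hilbert space hypocoercivity method that admits one slow mode. We conclude with explicit rates for the quartic double well.

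## 1 Introduction

Let $d\in\{1,2\}$, $\ell>0$ and $\mathbb T=(\mathbb R/\ell\mathbb Z)^d$. Fix an integer $r\ge2$ and a polynomial $F(\xi,s)=\sum_{j=0}^{2r}a_j(\xi)s^j$ with smooth real coefficients on $\mathbb T$ and $a_{2r}>0$. We suppress $\xi$, and primes denote derivatives in $s$. The associated energy is

$$E(u)=\int_{\mathbb T}\tfrac12|\nabla u|^2+\tfrac12u^2+F(u)\,d\xi,\qquad u\in H^1(\mathbb T).$$

For a friction $\gamma>0$ and a temperature $\varepsilon>0$, consider the degenerate stochastic differential equation

$$
\begin{aligned}
du_t&=v_t\,dt,\\
dv_t&=-\big(\gamma v_t+(1-\Delta)u_t+{:}F'(u_t){:}\big)dt+\sqrt{2\gamma\varepsilon}\,dW_t .
\end{aligned}\tag{1}
$$

Here $W$ is a cylindrical Brownian motion in $L^2(\mathbb T)$. The colons denote Wick ordering if $d=2$ and are omitted if $d=1$. The Gibbs measure $\mu$, formally proportional to $\exp(-(E(u)+\frac12\int v^2)/\varepsilon)$, is invariant. Let $(T_t)_{t\ge0}$ be the transition semigroup in $L^2(\mu)$. Hypocoercivity is an estimate of the form

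$$\|T_tg-\mu(g)\|\le\theta_1e^{-\theta_2t}\|g-\mu(g)\|.\tag{2}$$

We ask for the best $\theta_2$ when $E$ is not convex.

Suppose that $E$ has two local minima $m_\pm$. Let $E_*$ be the height of the mountain pass between them and $Z=\bigcup_iZ_i$ the set of saddles at which the two wells meet. At $z\in Z$ the Hessian has one negative eigenvalue $-\omega(z)^2$. Let $\mathcal D(z)$ be its renormalized determinant, defined in Section 3. The theory of Kramers [22] and Langer [23] predicts the rate

$$\Lambda_\varepsilon=\Big(\sum_\pm\mathcal D(m_\pm)^{\frac12}e^{-\frac{E_*-E(m_\pm)}\varepsilon}\Big)\sum_i(2\pi\varepsilon)^{-\frac{\dim Z_i}2}\int_{Z_i}\frac{\kappa(z)}{2\pi}\,\mathcal D(z)^{-\frac12}dz,\tag{3}$$

where $\kappa=\frac12(\sqrt{\gamma^2+4\omega^2}-\gamma)$ and $dz$ is the volume induced by $L^2(\mathbb T)$. We prove this prediction: as $\varepsilon\to0$, the best constant in (2) is $\theta_2=(1+o(1))\Lambda_\varepsilon$, and it is attained with $\theta_1=1+o(1)$.

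The Hilbert space hypocoercivity method is due to Dolbeault, Mouhot and Schmeiser [11], and Grothaus and Stilgenbauer settled its domain questions [16]. Eisenhuth and Grothaus [12] carried it over to infinite-dimensional Langevin dynamics, for convex potentials with a small bounded gradient. Some non-convex potentials are treated in [6]. Dimension-free rates under a lower Hessian bound are obtained in [10, 13]. Recently Barashkov, Di Gesù and Laarne [1] proved exponential $L^2$ convergence for the hyperbolic $\Phi^4_2$ and sine-Gordon models. These works bound $\theta_2$ from below and do not identify it.

In finite dimensions, formulas of type (3) are proved for reversible diffusions in [8, 19], and for the Langevin equation by Hérau, Hitrik and Sjöstrand [21], see also [7, 24]. In infinite dimensions they are known for parabolic equations: for $d=1$ by [3, 5, 9], and for $d=2$ on small tori by [4, 30]. For wave equations, [2, 26] compute the crossing frequencies of transition state theory, and [2] also treats the transmission coefficient in the absence of noise. To our knowledge, (3) has not been proved for any stochastic wave equation. The finite-dimensional proofs rely on semiclassical or hypoelliptic estimates that depend on the dimension. For $d=2$, moreover, the Hessians of the regularized energies have no common lower bound.

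The article is organized as follows. Section 2 fixes the notation. Section 3 contains the assumptions, a reduction to finitely many modes and two Gaussian estimates. In Section 4 we prove a second order regularity estimate and a Poincaré inequality with one exceptional direction, with constants independent of temperature and cutoff. The idea of combining a logarithmic Sobolev inequality with tail bounds for the bottom of the Hessian comes from [1]. We use it through the Gaussian inequality of Federbush and Gross [14, 15], which is also applied in [9]. Section 5 turns these estimates into a spectral decomposition of the semigroup. For a related use of hypocoercivity in finite dimensions see [27]. In Section 6 we construct an approximate eigenfunction, modelled on [7, 22], and prove the main theorem. Section 7 contains examples. The main results are:

- Apart from $0$ and one simple real eigenvalue $-\lambda_\varepsilon$, the spectrum of the generator stays at a distance of order one from the imaginary axis, and $\lambda_\varepsilon=(1+o(1))\Lambda_\varepsilon$. See Theorem 6.2.
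- The optimal form of (2) holds, and a metastable state decays according to an exponential law with rate $\lambda_\varepsilon$. See Corollary 6.3.

## 2 Notations

We write $(\cdot,\cdot)$ and $|\cdot|$ for the inner product and norm of the real space $L^2(\mathbb T)$. Set $Q=(1-\Delta)^{-1}$ and $|u|_1=|Q^{-1/2}u|$. Let $U_N$ be the space of real trigonometric polynomials with wave vectors $k\in\frac{2\pi}\ell\mathbb Z^d$, $|k|\le N$, and $\Pi_N$ the orthogonal projection onto it. Gradients on $U_N$ refer to $(\cdot,\cdot)$. Put

$$c_N=\ell^{-d}\sum_{|k|\le N}(1+|k|^2)^{-1},\qquad \bar c_N=(d-1)c_N .$$

For a polynomial $q$ and $b\in\mathbb R$ let $q^{[b]}=e^{-\frac b2\partial_s^2}q$. If $\psi$ is a centered Gaussian field with pointwise variance $c$, then ${:}q(\psi){:}=q^{[c]}(\psi)$, and

$$F^{[b+\varepsilon c]}(w+\sqrt\varepsilon\,\psi)=\sum_j\frac{\varepsilon^{j/2}}{j!}\,(\partial_s^jF^{[b]})(w)\,{:}\psi^j{:}.\tag{4}$$

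The regularized energy on $U_N$ is $E_N(u)=\frac12|u|_1^2+\int F^{[\varepsilon\bar c_N]}(u)$. Let $\mu_N$ be the probability measure on $U_N\times U_N$ proportional to $\ex(-(E_N(u)+|v|^2/2)/\varepsilon)$, where $\ex=\exp$. The Galerkin approximation of (1) has the generator $L=S+A$, with

$$S=\gamma(\varepsilon\Delta_v-v\cdot\nabla_v),\qquad A=v\cdot\nabla_u-\nabla E_N\cdot\nabla_v .$$

Its semigroup is $T^N_t$. We also use $G=-\varepsilon\Delta_u+\nabla E_N\cdot\nabla_u$, which acts on functions of $u$. Smooth compactly supported functions form a core for $L$, $L^*=S-A$ and $G$, see [20].

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of the real space $L^2(\mu_N)$ or $L^2(\mu)$. The operator $\langle h,\cdot\rangle g$ is denoted by $g\otimes h$, and $\mu$ also stands for the projection onto the constants. Finally $\mathcal E(g)=-\langle g,Lg\rangle=\gamma\varepsilon\|\nabla_vg\|^2$.

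A second cutoff $K<N$ will separate low from high modes. Constants $c,C>0$ may depend on $F,\ell,\gamma$, but not on $K,N,\varepsilon$. Constants $C_K$ may depend on $K$. The phrase *for small $\varepsilon$* means: for $\varepsilon\le\varepsilon_0(K)$ and $N\ge N_0(K,\varepsilon)$. Accordingly $o(1)$ refers to $N\to\infty$ followed by $\varepsilon\to0$, with $K$ fixed.

## 3 Assumptions and preliminaries

Let $H_z=1-\Delta+F''(z)$ be the Hessian of $E$ at $z$, and fix $M\ge1$ with $F''\ge-M$. The following is assumed throughout.

**Assumption 3.1**

(i) There are two distinct critical points $m_\pm$ of $E$ with $H_{m_\pm}$ positive definite. At every other critical point $z$, the operator $H_z$ has a negative eigenvalue.

(ii) Let $E_*$ be the infimum of $\max E$ over continuous paths from $m_-$ to $m_+$. Let $D_\pm$ be the component of $\{E<E_*\}$ containing $m_\pm$, and $Z=\overline D_+\cap\overline D_-$. Then $Z$ is a finite disjoint union of compact connected smooth submanifolds $Z_i$ of $H^1(\mathbb T)$. For $z\in Z_i$, the kernel of $H_z$ is the tangent space of $Z_i$, and $H_z$ has exactly one negative eigenvalue $-\omega(z)^2$.

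Points of $Z$ are always critical, with at most one negative eigenvalue. Indeed, by the splitting lemma, $\{E<E_*\}$ is locally connected near any other point. So (ii) is a non-degeneracy condition, and it concerns only the relevant saddles.

For $z\in Z\cup\{m_\pm\}$ let $\pi_z$ be the orthogonal projection onto $\ker H_z$, and put $B_z=Q^{1/2}(F''(z)+\pi_z)Q^{1/2}$. This operator is Hilbert–Schmidt, and of trace class if $d=1$. Define

$$\mathcal D(z)=|\det(1+B_z)|\quad(d=1),\qquad \mathcal D(z)=|{\det}_2(1+B_z)|\,e^{\operatorname{tr}(Q\pi_z)}\quad(d=2),$$

where $\det_2$ is the Carleman–Fredholm determinant. These numbers are positive.

The solution of (1) is the limit of its Galerkin approximations. We use only the following two properties. The marginals of $\mu_N$ on finitely many modes converge to those of $\mu$ in total variation. Moreover,

$$\langle f,T^N_tg\rangle_{L^2(\mu_N)}\to\langle f,T_tg\rangle_{L^2(\mu)}\tag{5}$$

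for bounded continuous $f,g$ that depend on finitely many modes. For $d=2$ and constant coefficients see [18, 29]; the case $d=1$ is simpler. For $\xi$-dependent coefficients we take (5) as the definition of the semigroup under study. Our estimates for $T^N_t$ do not rely on (5).

Let $K^2\ge2M$ and $x\in U_K$. For $K<N\le\infty$, with $U_\infty=H^1(\mathbb T)$, let $w_N(x)$ minimize $E$ over $\{u\in U_N:\Pi_Ku=x\}$. Put $\Sigma_N=E\circ w_N$, $w=w_\infty$ and $\Sigma=\Sigma_\infty$.

**Lemma 3.2**

(i) *The function $\Sigma$ is smooth and tends to infinity at infinity. Locally uniformly, $w_N\to w$ in $H^1$ and $\Sigma_N\to\Sigma$ in $C^1$. The norm $|w_N(x)|_1$ is bounded in terms of $|x|_1$ alone.*

(ii) *$\Pi_K$ maps the critical points of $E$ bijectively onto those of $\Sigma$ and preserves index and nullity. The set $\{\Sigma<E_*\}$ has exactly two components $D^K_\pm\ni x_\pm=\Pi_Km_\pm$. Their closures cover $\{\Sigma\le E_*\}$ and intersect in $Z^K=\Pi_KZ\ne\emptyset$.*

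(iii) *For $z\in Z$ let $-\omega_K^2$ be the negative eigenvalue of $\nabla^2\Sigma(\Pi_Kz)$ and $\mathsf e$ a unit eigenvector. Then $\omega_K^2\le M$ and $|\mathsf e|_1^2\le M$. As $K\to\infty$, we have $\omega_K\to\omega$ uniformly on $Z$. Uniformly on $Z\cup\{m_\pm\}$,*

$$\mathcal D_K(z):=e^{-\bar c_K\int F''(z)}\,\big|{\det}'\nabla^2\Sigma(\Pi_Kz)\big|\det(Q|_{U_K})\to\mathcal D(z),$$

*where $\det'$ omits zero eigenvalues.*

*Proof.* If $\Pi_Kh=0$, then $(h,H_uh)\ge|h|_1^2-M|h|^2\ge\frac12|h|_1^2$ for every $u$. Hence $E$ is uniformly convex on the fibres of $\Pi_K$, and $w_N$ is smooth by the implicit function theorem. Item (i) follows from

$$\tfrac14|w_N-w|_1^2\le\Sigma_N-\Sigma\le E(\Pi_Nw)-E(w),\qquad \tfrac12|w_N|_1^2-C\le\Sigma_N\le E,$$

and from $\nabla\Sigma_N=\Pi_K\nabla E(w_N)$. Differentiating once more gives

$$(e,\nabla^2\Sigma(x)e)=\min\{(h,H_{w(x)}h):\Pi_Kh=e\}.\tag{6}$$

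This proves the first claim in (ii). The sublevel sets of $E$ have convex fibres over those of $\Sigma$ and contain the section $w$, so $\Pi_K$ matches their components. Each component of $\{\Sigma<E_*\}$ contains a local minimum. Each point of $\{\Sigma\le E_*\}$ outside the closure of $\{\Sigma<E_*\}$ is a local minimum. The only local minima are $x_\pm$. They lie in one component of the compact set $\{\Sigma\le E_*+\delta\}$ for all $\delta>0$, hence also for $\delta=0$. This proves (ii).

By (6), $-\omega_K^2$ is the minimum of $(h,H_zh)$ over $|\Pi_Kh|=1$, and $-\omega_K^2\ge|\mathsf e|_1^2-M$. A minimizer satisfies $|h|_1^2\le M|h|^2\le M+MK^{-2}|h|_1^2$, so $|h|^2\le1+2MK^{-2}$. Therefore $\omega^2\le\omega_K^2\le(1+2MK^{-2})\omega^2$.

Finally, split $B=Q^{1/2}F''(z)Q^{1/2}$ into blocks with respect to $U_K\oplus U_K^\perp$. By (6),

$$Q^{1/2}\nabla^2\Sigma\,Q^{1/2}=1+B_{11}-B_{12}(1+B_{22})^{-1}B_{21}.$$

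The last term has trace norm at most $2\|B_{21}\|_{HS}^2\to0$. The projection onto $\ker\nabla^2\Sigma=\Pi_K\ker H_z$ converges to $\pi_z$ in trace norm, and $\operatorname{tr}B_{11}=c_K\int F''(z)$. Now use $\det(1+\cdot)=\det_2(1+\cdot)e^{\operatorname{tr}}$ and the continuity of $\det_2$ in the Hilbert–Schmidt norm. Uniformity follows from the compactness of $Z$. □

Let $\psi$ be the centered Gaussian field with covariance $Q$ on $U_N$ or on $U_N\ominus U_K$. We write $\mathbb E$ for its expectation and $\|\cdot\|_p$ for its $L^p$ norms. Put $\psi_n=\Pi_n\psi$ and $\alpha=1/(6r)$. Let $\mathcal N$ be the number operator, which multiplies ${:}\psi^j{:}$ by $j$. In particular $\mathcal N{:}q(\psi){:}={:}\psi q'(\psi){:}$. The next lemma is Nelson's argument [28].

**Lemma 3.3**

(i) *For $1\le j\le2r$, $n\ge1$ and $b\in L^2(\mathbb T)$, the field $\delta_n={:}\psi^j{:}-{:}\psi_n^j{:}$ satisfies*

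$$\|(b,\delta_n)\|_2\le Cn^{-\alpha}|b|,\qquad \mathbb E\|\delta_n\|^2_{H^{-1/2}}\le Cn^{-2\alpha}.$$

(ii) *Let $X$ be a real random variable, $b\in\mathbb R$ and $B>0$. Suppose that for each $n\ge2$ there is a Hilbert space valued polynomial $Y_n$ in $\psi$, of degree at most $2r$, such that $\|Y_n\|_2\le Bn^{-\alpha}$ and $X\le b+B(\log n)^{r^2}$ whenever $Y_n$ has norm at most one. Then $\mathbb Ee^{pX}\le C(p,B)e^{pb}$ for all $p>0$.*

*Proof.* Let $\Gamma,\Gamma_n$ be the covariance kernels of $\psi,\psi_n$. The covariance of $\delta_n$ is $j!(\Gamma^j-\Gamma_n^j)$. By the Hausdorff–Young inequality, $\Gamma$ and $\Gamma_n$ are bounded in $L^{3j}$ and $\|\Gamma-\Gamma_n\|_{L^{3j}}\le Cn^{-2/(3j)}$. So $\|\Gamma^j-\Gamma_n^j\|_{L^3}\le Cn^{-2\alpha}$. Item (i) follows, since the kernel of $Q^{1/2}$ lies in $L^{3/2}$.

By hypercontractivity, $X>b+B(\log n)^{r^2}$ has probability at most $C\exp(-cn^{\alpha/r})$, with constants depending on $B$. Summing over $n$ gives (ii). □

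## 4 Functional inequalities for the Gibbs measure

**Lemma 4.1** *Let $V$ be a polynomial in $\psi$ that is bounded below. Let $\nu$ be the probability measure with density proportional to $e^{-V}$ with respect to the law of $\psi$. Let $g$ be smooth and bounded with bounded gradient.*

(i) *For measurable $Y\ge0$,*
$$\int Yg^2d\nu\le2\int|\nabla g|^2d\nu+\log\mathbb Ee^{Y-\mathcal NV}\int g^2d\nu .$$

(ii) *If $\mathbb Ee^{-2\mathcal NV}\le2$, then $\operatorname{Var}_\nu g\le4\int|\nabla g|^2d\nu$.*

*Proof.* Normalize $\mathbb Ee^{-V}=1$, and put $h=ge^{-V/2}$ and $I=\mathbb E|Q^{1/2}\nabla h|^2$. Since $Q\le1$, Gaussian integration by parts gives

$$\int|\nabla g|^2d\nu\ge\mathbb E\big|Q^{1/2}(\nabla h+\tfrac12h\nabla V)\big|^2\ge I+\tfrac12\mathbb E[h^2\mathcal NV].$$

The Gaussian logarithmic Sobolev inequality and the entropy inequality give $\mathbb E[Xh^2]\le2I+\mathbb Eh^2\log\mathbb Ee^X$. The choice $X=Y-\mathcal NV$ proves (i).

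For (ii), subtract a constant from $g$ so that $\mathbb Eh=0$. Then $\frac12I\ge\frac12\mathbb Eh^2$. The choice $X=-2\mathcal NV$ gives $\frac12I+\frac12\mathbb E[h^2\mathcal NV]\ge-\frac14\mathbb Eh^2$. Add the two bounds. □

From now on $x=\Pi_Ku$ and $B_R=\{x\in U_K:|x|_1\le R\}$.

**Proposition 4.2** *For small $\varepsilon$ and $g\in C_c^\infty(U_N)$,*

$$\varepsilon^2\|\nabla^2g\|^2\le C\big(\|Gg\|^2+\varepsilon\|\nabla g\|^2\big),\tag{7}$$

*with the Hilbert–Schmidt norm on the left. Moreover, with $C$ independent of $R$,*

$$\|g1_{x\notin B_R}\|^2\le CR^{-2}\big(\|g\|^2+\varepsilon^2\|\nabla g\|^2\big),\qquad \mu_N(x\notin B_R)\le e^{(C-R^2/8)/\varepsilon}.\tag{8}$$

*Proof.* Write $u=\sqrt\varepsilon\,\psi$ with $\psi\in U_N$, and let $\hat F=F^{[\varepsilon(\bar c_N-c_N)]}$. The coefficients of $\hat F$ are bounded uniformly. The law of $\psi$ under $\mu_N$ has the form of Lemma 4.1, with $V=\varepsilon^{-1}\int{:}\hat F(\sqrt\varepsilon\psi){:}$.

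Both $V$ and $\mathcal NV$ have the form $X=\varepsilon^{-1}\int{:}q(\sqrt\varepsilon\psi){:}$, where $q$ has degree $2r$ and a positive leading coefficient. Let $X_n$ be the same expression with $\psi_n$ in place of $\psi$. Since $q^{[b]}\ge-C(1+b)^r$ for $b\ge0$, we have $X_n\ge-C/\varepsilon-Cc_n^r$. Also $\|X-X_n\|_2\le C\varepsilon^{-1/2}n^{-\alpha}$. Apply Lemma 3.3 (ii) to $-X$ with $Y_n=X-X_{n'}$ and $n'=\lceil n\varepsilon^{-1/\alpha}\rceil$. Since $c_{n'}^r\le C(\log n)^r+C/\varepsilon$, we obtain

$$\mathbb Ee^{-2V}+\mathbb Ee^{-2\mathcal NV}\le e^{C/\varepsilon}.\tag{9}$$

Let $\Xi(u)$ be the negative part of the lowest eigenvalue of $\nabla^2E_N(u)$. This Hessian is the restriction to $U_N$ of $1-\Delta+{:}\hat F''(\sqrt\varepsilon\psi){:}$. Write

$${:}\hat F''(\sqrt\varepsilon\psi){:}={:}\hat F''(\sqrt\varepsilon\psi_n){:}+\mathsf r_n .$$

The first term is at least $-C(1+\varepsilon c_n)^{r-1}$. For the second, $|(\mathsf r_n,h^2)|\le C_1\|\mathsf r_n\|_{H^{-1/2}}|h|_1^2$. Hence $\Xi/\varepsilon\le C/\varepsilon+Cc_n^{r-1}$ whenever $C_1\|\mathsf r_n\|_{H^{-1/2}}\le1$. Lemma 3.3 gives $\mathbb Ee^{2\Xi/\varepsilon}\le e^{C/\varepsilon}$.

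Apply Lemma 4.1 (i) with $Y=\Xi/\varepsilon$ to each partial derivative of $g$. Using (9) and $\nabla_\psi=\sqrt\varepsilon\,\nabla_u$, we get

$$\int\Xi|\nabla g|^2d\mu_N\le2\varepsilon^2\|\nabla^2g\|^2+C\|\nabla g\|^2.$$

Insert this into Bochner's identity

$$\|Gg\|^2=\varepsilon^2\|\nabla^2g\|^2+\varepsilon\int(\nabla g,\nabla^2E_N\nabla g)\,d\mu_N .$$

This proves (7) for $\varepsilon\le\frac14$.

For the first bound in (8), take $Y=R^2(8\varepsilon)^{-1}1_{x\notin B_R}$ in Lemma 4.1 (i). Then $\mathbb Ee^{2Y}\le\mathbb E\exp(\frac14|\Pi_K\psi|_1^2)\le C_K\le e^{1/\varepsilon}$. The same exponential moment shows that $\{x\notin B_R\}$ has Gaussian probability at most $C_Ke^{-R^2/4\varepsilon}$. The second bound now follows from the Cauchy–Schwarz inequality, (9), and $\mathbb Ee^{-V}\ge e^{-\mathbb EV}\ge e^{-C/\varepsilon}$. □

We now fix $R$ so large that three conditions hold. The factor $CR^{-2}$ in (8) is at most $\frac14$. The second bound in (8) is at most $e^{-(E_*-\min E)/\varepsilon}$. Finally $|u|_1<R$ whenever $E(u)\le E_*+1$.

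Let $\rho$ be the density of $x$ under $\mu_N$, and $\mu^x$ the conditional law of $u$ given $x$.

**Proposition 4.3** *There is $K_0$ such that for $K\ge K_0$, small $\varepsilon$ and all $x\in B_{2R}$ the following hold.*

(i) *With a number $\Theta$ independent of $x$,*
$$\rho(x)=\big(1+O(K^{-\alpha})\big)\,\Theta\,\exp\Big(-\frac{\Sigma(x)}\varepsilon+\frac{\bar c_K}2\int F''(w(x))\Big).$$

(ii) $\operatorname{Var}_{\mu^x}g\le4\varepsilon\int|\nabla g|^2d\mu^x$.

(iii) *For $e\in U_K$,*
$$\int\big(e,\nabla E_N(u)-\nabla\Sigma(x)\big)^2d\mu^x\le CK^{-2\alpha}\varepsilon\,|e|_1^2 .$$

*Proof.* Write $w_N$ for $w_N(x)$. By Lemma 3.2 it is bounded in every $L^p$, $p<\infty$, uniformly in $K$ and $N$. Let $u=w_N+\sqrt\varepsilon\,\psi$ with $\psi\in U_N\ominus U_K$. Put $\vartheta=\bar c_N-c_N+c_K$ and $\tilde F=F^{[\varepsilon\vartheta]}$. Note that $\vartheta=\bar c_K+O(K^{-1})$. By (4) and the Euler–Lagrange equation of $w_N$,

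$$\frac{E_N(u)}\varepsilon=\frac{\Sigma_N(x)}\varepsilon+\frac1\varepsilon\int(\tilde F-F)(w_N)+\frac12|\psi|_1^2+V,\tag{10}$$

where

$$V=\varepsilon^{-1/2}\int(\tilde F'-F')(w_N)\,\psi+\int{:}q(\psi){:},\qquad q(s)=\sum_{j=2}^{2r}\frac{\varepsilon^{j/2-1}}{j!}\tilde F^{(j)}(w_N)s^j .$$

The first term of $V$ is Gaussian with variance at most $C_K\varepsilon$. Since $\psi_K=0$, Lemma 3.3 (i) gives $\|V\|_2+\|\mathcal NV\|_2\le CK^{-\alpha}$. We claim that

$$\mathbb Ee^{-8V}+\mathbb Ee^{-8\mathcal NV}\le C.\tag{11}$$

Let $\tilde q$ be either $q$ or $sq'$. For small $\varepsilon$ we have $\tilde F''(s)\ge-C+cs^{2r-2}$. Equivalence of norms on $\mathbb R^2$ gives $\int_0^1(1-t)(a+tb)^{2r-2}dt\ge cb^{2r-2}$. Hence Taylor's formula yields

$$\tilde q(s)\ge-C_2s^2+c\,\varepsilon^{r-1}s^{2r}.$$

The coefficients satisfy $|\tilde F^{(j)}(w_N)|\le C(1+|w_N|)^{2r-j}$. So for $b\ge0$,

$$|\tilde q^{[b]}(s)-\tilde q(s)|\le C(1+b)^r\big(1+|w_N|+\sqrt\varepsilon|s|\big)^{2r-2}.$$

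Young's inequality now gives

$$\tilde q^{[b]}(s)+C_2s^2\ge-C(1+b)^{r^2}(1+|w_N|)^{2r-2}.$$

Let $X=\int{:}\tilde q(\psi)+C_2\psi^2{:}$, and let $X_n$ be the same expression with $\psi_n$. Then $X_n\ge-C(\log n)^{r^2}$ for $n\ge2$, and $\|X-X_n\|_2\le Cn^{-\alpha}$. By Lemma 3.3 (ii), all moments of $e^{-X}$ are bounded. Also $\mathbb E\exp(32C_2\int{:}\psi^2{:})\le C$ for large $K$, by direct Gaussian integration. Hölder's inequality proves (11).

From $|e^{-y}-1|\le|y|(1+e^{-y})$, (11) and hypercontractivity we get

$$\|e^{-V}-1\|_2+\|e^{-2\mathcal NV}-1\|_2\le CK^{-\alpha}.\tag{12}$$

The second term on the right of (10) equals $-\frac\vartheta2\int F''(w_N)+O(C_K\varepsilon)$. Thus (10), (12) and Lemma 3.2 (i) give (i). Item (ii) follows from (12) and Lemma 4.1 (ii).

Finally, by (4),

$$(e,\nabla E_N(u)-\nabla\Sigma_N(x))=\int e\,(\tilde F'-F')(w_N)+\sum_{j\ge1}\frac{\varepsilon^{j/2}}{j!}\int e\,\tilde F^{(j+1)}(w_N)\,{:}\psi^j{:}.$$

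Its Gaussian $L^4$ norm is at most $(C_K\varepsilon+CK^{-\alpha}\sqrt\varepsilon)|e|_1$. By (12), the density of $\mu^x$ with respect to the Gaussian law is bounded in $L^2$. Since $\nabla\Sigma_N\to\nabla\Sigma$, we obtain (iii). □

We fix $K_0$ so large that the factor $1+O(K^{-\alpha})$ in (i) lies in $[\frac12,2]$. The next proof uses the two-scale decomposition of [17] and a Lyapunov argument in the spirit of [25].

**Proposition 4.4** *There is $\nu_0>0$ such that, for small $\varepsilon$, the spectral subspace of $G$ for $[0,\nu_0)$ has dimension at most two.*

*Proof.* Take $K=K_0$. Let $O_\pm$ be small balls around $x_\pm$ on which $\Sigma$ is uniformly convex. We first show that

$$\int\phi^2e^{-\Sigma/\varepsilon}dx\le C\varepsilon\int|\nabla\phi|^2e^{-\Sigma/\varepsilon}dx\tag{13}$$

for smooth $\phi$ supported in $B_{2R}$ with $\int_{O_\pm}\phi\,e^{-\Sigma/\varepsilon}dx=0$.

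The critical points in $B_{2R}$ other than $x_\pm$ form a compact set. At each of them $\nabla^2\Sigma$ has a negative eigenvalue. A partition of unity therefore gives a smooth field of positive definite matrices $\mathsf M$ with $\operatorname{tr}(\mathsf M\nabla^2\Sigma)<0$ on this set. Let $X=\delta\,\mathsf M\nabla\Sigma$, with $\delta>0$ so small that $X\cdot\nabla\Sigma-|X|^2\ge c|\nabla\Sigma|^2$ on $B_{2R}$. Expanding $\varepsilon|\nabla\phi-\phi X/\varepsilon|^2\ge0$ and integrating by parts gives

$$\varepsilon\int|\nabla\phi|^2e^{-\Sigma/\varepsilon}dx\ge\int\Big(-\operatorname{div}X+\frac c\varepsilon|\nabla\Sigma|^2\Big)\phi^2e^{-\Sigma/\varepsilon}dx .$$

For small $\varepsilon$ the bracket is at least $c$ outside $O_\pm$ and at least $-C$ inside. On each ball the Poincaré inequality for uniformly log-concave measures holds with constant $C\varepsilon$. This proves (13).

Now let $g\in C_c^\infty(U_N)$ and $\bar g(x)=\mu^x(g)$. We have

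$$\nabla\bar g=\mu^x(\nabla_xg)-\varepsilon^{-1}\operatorname{Cov}_{\mu^x}(g,\nabla_xE_N).$$

By Proposition 4.3 (ii) and (iii), $|\nabla\bar g|^2\le C\mu^x(|\nabla g|^2)$ on $B_{2R}$. Let $\chi$ be a cutoff that equals one on $B_R$ and is supported in $B_{2R}$. Impose on $g$ the two linear conditions under which (13) applies to $\phi=\chi\bar g$. By Proposition 4.3 (i), the weight in (13) may be replaced by $\rho$. Hence

$$
\begin{aligned}
\|g\|^2&\le\|g1_{x\notin B_R}\|^2+\int_{B_R}\operatorname{Var}_{\mu^x}(g)\,\rho\,dx+\int\phi^2\rho\,dx\\
&\le(\tfrac14+C\varepsilon)\|g\|^2+C\varepsilon\|\nabla g\|^2 .
\end{aligned}
$$

So $\langle g,Gg\rangle=\varepsilon\|\nabla g\|^2\ge\nu_0\|g\|^2$ on a subspace of codimension at most two. The min–max principle concludes the proof. □

## 5 The Hilbert space hypocoercivity method with one slow mode

In this section $\varepsilon$ is small. Let $P$ denote integration over $v$, and let $g^\perp=g-Pg$. Let $\mathcal H$ be the space of mean-zero functions in $L^2(\mu_N)$. Let $P_1$ be the orthogonal projection onto the mean-zero part of the subspace in Proposition 4.4. It has rank at most one.

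**Lemma 5.1** *There is an inner product $\langle\cdot,\cdot\rangle_*$ with $\frac12\|g\|^2\le\|g\|_*^2\le2\|g\|^2$ such that*

$$-\langle g,Lg\rangle_*\ge c\,\|g-P_1g\|^2\qquad\text{for all }g\in D(L)\cap\mathcal H.\tag{14}$$

*Proof.* We use the modified norm of [11]. Since $(AP)^*AP=GP$, the operator $J=A(1+G)^{-1}P$ has norm at most $\frac12$. For $0<\theta\le\frac12$ put

$$\langle g,h\rangle_*=\langle g,h\rangle-\theta\langle Jg,h\rangle-\theta\langle g,Jh\rangle .$$

Let $g\in C_c^\infty$, $\phi=(1+G)^{-1}Pg$, and

$$m^2=\langle G\phi,Pg\rangle=\|G\phi\|^2+\varepsilon\|\nabla\phi\|^2 .$$

Then $Jg=v\cdot\nabla\phi$, and

$$L^*Jg=G\phi-\nabla^2\phi:(v\otimes v-\varepsilon I)-\gamma\,v\cdot\nabla\phi .$$

The last two terms are annihilated by $P$. Their squared norms are $2\varepsilon^2\|\nabla^2\phi\|^2$ and $\gamma^2\varepsilon\|\nabla\phi\|^2$, and both are at most $Cm^2$ by (7). These identities hold for $\phi\in C_c^\infty$, and they extend to $D(G)$ by (7). Hence

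$$\langle Jg,Lg\rangle\ge m^2-Cm\|g^\perp\| .$$

Next, $PLg=-(AP)^*g^\perp$ and $\|A(1+G)^{-1/2}P\|\le1$, so $|\langle g,JLg\rangle|\le\|g^\perp\|^2$. The Gaussian Poincaré inequality gives $\mathcal E(g)\ge\gamma\|g^\perp\|^2$. Altogether, for a small fixed $\theta$,

$$-\langle g,Lg\rangle_*\ge\gamma\|g^\perp\|^2+\theta\big(m^2-Cm\|g^\perp\|-\|g^\perp\|^2\big)\ge c\big(\|g^\perp\|^2+m^2\big).$$

This extends to $D(L)$. For $g\in\mathcal H$ we have $m^2\ge\frac{\nu_0}{1+\nu_0}\|Pg-P_1g\|^2$, which gives (14). □

**Theorem 5.2** *Let $f\in\mathcal H\cap D(L)\cap D(L^*)$ be a unit vector. Suppose that $\eta=\|Lf\|+\|L^*f\|$ is smaller than a suitable constant. Then there are a real number $\lambda$ and a projection $\mathsf P$ of rank one such that*

$$\|T^N_t-\mu_N-e^{-\lambda t}\mathsf P\|\le Ce^{-ct}\qquad(t\ge0),\tag{15}$$

$$|\lambda-\mathcal E(f)|\le C\|Lf\|\,\|L^*f\|,\qquad\|\mathsf P-f\otimes f\|\le C\sqrt\eta .$$

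*Proof.* By (14), $\|f-P_1f\|\le C\sqrt\eta$. So $P_1=\phi_1\otimes\phi_1$, where $\phi_1$ is a unit vector that depends only on $u$ and satisfies $\|f-\phi_1\|\le C\sqrt\eta$.

Let $L'$ be the compression of $L$ to $\mathcal H'=\mathcal H\cap f^\perp$. It is m-dissipative, because it is dissipative and $L-(0\oplus L')$ is bounded on $\mathcal H$. For $g\in D(L')$ we have $\|P_1g\|\le C\sqrt\eta\|g\|$ and $\|Lg-L'g\|\le\eta\|g\|$. Thus (14) gives $-\langle g,L'g\rangle_*\ge c\|g\|^2$. Hence there is $c'>0$ such that $\|(L'+\lambda)g\|\ge c\|g\|$ for all real $\lambda\le c'$. By the method of continuity, $L'+\lambda$ is invertible for these $\lambda$, with uniformly bounded inverse.

Put $h_\lambda=-(L'+\lambda)^{-1}(1-f\otimes f)Lf$, so that $\|h_\lambda\|\le C\|Lf\|$. The vector $\phi=f+h_\lambda$ satisfies $L\phi=-\lambda\phi$ if and only if

$$\lambda=\mathcal E(f)-\langle L^*f,h_\lambda\rangle .$$

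The right side is continuous in $\lambda$ and differs from $\mathcal E(f)\le\eta$ by at most $C\|Lf\|\|L^*f\|$. The intermediate value theorem gives a solution in $[-c',c']$ with the asserted bound.

As in [21], we use the reflection $\mathcal Rg(u,v)=g(u,-v)$, which satisfies $\mathcal RL\mathcal R=L^*$. Thus $\mathcal R\phi$ is an eigenvector of $L^*$. Since $\mathcal R\phi_1=\phi_1$, both $\phi$ and $\mathcal R\phi$ lie within $C\sqrt\eta$ of $f$. So

$$\mathsf P=\frac{\phi\otimes\mathcal R\phi}{\langle\mathcal R\phi,\phi\rangle}$$

is a projection that commutes with $T^N_t$, and $\|\mathsf P-f\otimes f\|\le C\sqrt\eta$. On the invariant subspace $\mathcal H\cap\ker\mathsf P$ we have $\|P_1g\|\le C\sqrt\eta\|g\|$. There (14) yields $\frac d{dt}\|T^N_tg\|_*^2\le-c\|T_t^Ng\|_*^2$, which proves (15). □

## 6 The sharp rate of the Langevin dynamics

Fix $E'$ with $\max_\pm E(m_\pm)<E'<E_*$, and define the wells

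$$\mathcal W^K_\pm=\{(u,v):\ x\in D^K_\pm,\ \Sigma(x)<E'\}.$$

Let $\iota_K$ be the indicator function of $\mathcal W_+^K$, centered and normalized in $L^2$. Define $\Lambda^K_\varepsilon$ by (3), with $\Pi_KZ_i,\omega_K,\mathcal D_K$ in place of $Z_i,\omega,\mathcal D$. On the tangent spaces of $Z$, the map $\Pi_K$ tends uniformly to an isometry. So Lemma 3.2 gives

$$\lim_{K\to\infty}\ \sup_{\varepsilon>0}\big|\Lambda_\varepsilon^K/\Lambda_\varepsilon-1\big|=0.\tag{16}$$

**Proposition 6.1** *For $K\ge K_0$ and small $\varepsilon$ there is a unit vector $f\in\mathcal H\cap D(L)\cap D(L^*)$ with $\|f-\iota_K\|=o(1)$ and*

$$\mathcal E(f)=(1+O(K^{-\alpha}))\Lambda^K_\varepsilon,\qquad\|Lf\|^2\le CK^{-2\alpha}\mathcal E(f),\qquad\|L^*f\|^2\le C\mathcal E(f).$$

*Proof.* The function $f$ will depend only on $x$ and $\Pi_Kv$, and in this proof we write $v$ for $\Pi_Kv$. Put $k=\dim U_K$.

*Step 1: coordinates near the saddles.* For $x$ in a tubular neighbourhood of $Z^K$, let $z$ be the nearest point of $Z^K$ and $\mathsf n=x-z$. Let $\mathsf e$ be the unit eigenvector of $\nabla^2\Sigma(z)$ with eigenvalue $-\omega_K^2$. By the Morse–Bott lemma, near $z$ the set $\{\Sigma<E_*\}$ has two components, distinguished by the sign of $(\mathsf e,\mathsf n)$. One lies in $D_+^K$ and the other in $D_-^K$. We orient $\mathsf e$ towards $D_+^K$, which makes it a smooth function of $z$.

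Let $\kappa>0$ solve $\kappa(\kappa+\gamma)=\omega_K^2$, and define

$$y=(\mathsf e,\mathsf n),\qquad p=(\mathsf e,v),\qquad\beta=\sqrt{\kappa/\gamma},\qquad\zeta=\beta\big((\kappa+\gamma)y+p\big).$$

In the variables $(\omega_Ky,p)$, the quadratic form $\frac12p^2-\frac12\omega_K^2y^2+\zeta^2$ has the Hessian

$$\begin{pmatrix}1+2\beta^2&2\beta\sqrt{1+\beta^2}\\2\beta\sqrt{1+\beta^2}&1+2\beta^2\end{pmatrix}.\tag{17}$$

This matrix has determinant one. Since $\omega_K^2\le M$, it is positive definite uniformly in $K$. If $\zeta y\le0$, then $|p|\ge(\kappa+\gamma)|y|$, where $\kappa+\gamma>\omega_K$. Hence, if $\delta>0$ is small and $|\mathsf n|\le3\delta$,

$$\Sigma(x)+\tfrac12|v|^2+\zeta^2\,1_{\zeta y>0}\ge E_*+C_K^{-1}\big(|\mathsf n|^2+|v|^2\big).\tag{18}$$

We also take $\delta$ so small that the tube $\{|\mathsf n|\le3\delta\}$ lies in $B_R\cap\{\Sigma>E'\}$.

*Step 2: definition of $f$.* Let $\chi(x)$ be a cutoff that equals one for $|\mathsf n|\le\delta$ and vanishes for $|\mathsf n|\ge2\delta$. The compact sets $\overline D^K_\pm\setminus\{|\mathsf n|<\delta\}$ are disjoint. Choose a smooth $\theta:U_K\to[0,1]$, supported in $B_R$, that equals one near the first and zero near the second. By compactness there is $\delta'>0$ with the following property. On $\{\Sigma\le E_*+\delta'\}\setminus\{|\mathsf n|<\delta\}$ we have $\nabla\theta=0$, and there $\theta=1_{y>0}$ whenever $|\mathsf n|\le2\delta$.

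Let $\Psi$ be the standard normal distribution function. Below, $\Psi$ and $\Psi'$ are evaluated at $\zeta/\sqrt\varepsilon$. Define

$$f_0=\chi\Psi+(1-\chi)\theta,\qquad f=\frac{f_0-\mu_N(f_0)}{(\operatorname{Var}f_0)^{1/2}} .$$

The function $f_0$ is bounded and its derivatives have polynomial growth. So it lies in $D(L)\cap D(L^*)$.

*Step 3: variance and Dirichlet form.* Put $\Theta'=\Theta\,(2\pi\varepsilon)^{k/2}\det(Q|_{U_K})^{1/2}$. Proposition 4.3 (i) and Laplace's method give

$$\mu_N(\mathcal W^K_\pm)=(1+O(K^{-\alpha}))\,\Theta'\,\mathcal D_K(m_\pm)^{-\frac12}e^{-E(m_\pm)/\varepsilon}.$$

The complement of the two wells has measure $o(1)\min_\pm\mu_N(\mathcal W^K_\pm)$. Inside $B_R$ this holds because $\Sigma\ge E'$ there. Outside $B_R$ it follows from (8) and the choice of $R$. Since $f_0=1$ on $\mathcal W_+^K$ and $f_0=0$ on $\mathcal W_-^K$, we obtain $\|f-\iota_K\|=o(1)$ and

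$$\frac1{\operatorname{Var}f_0}=(1+o(1))\sum_\pm\frac1{\mu_N(\mathcal W^K_\pm)} .$$

Next,

$$\mathcal E(f_0)=\gamma\int\chi^2\beta^2\Psi'^2d\mu_N=\int\chi^2\frac\kappa{2\pi}e^{-\zeta^2/\varepsilon}d\mu_N .$$

By (18), Laplace's method applies, with the non-degenerate manifold of minima $Z^K\times\{0\}$. By (17), the Gaussian integral over $(y,p)$ equals $2\pi\varepsilon/\omega_K$. Thus

$$\mathcal E(f_0)=(1+O(K^{-\alpha}))\,\Theta'e^{-E_*/\varepsilon}\sum_i(2\pi\varepsilon)^{-\frac{\dim Z_i}2}\int_{\Pi_KZ_i}\frac\kappa{2\pi}\mathcal D_K^{-\frac12}dz .$$

Dividing by the variance proves the formula for $\mathcal E(f)$.

*Step 4: the residuals.* We have

$$Lf_0=\chi L\Psi+(\Psi-\theta)\,v\cdot\nabla\chi+(1-\chi)\,v\cdot\nabla\theta .$$

The last two terms have squared norm $o(1)\mathcal E(f_0)$. On $\{\Sigma>E_*+\delta'\}$ this follows from Proposition 4.3 (i). On the complement the last term vanishes. The middle term is supported in $\{|\mathsf n|\ge\delta\}$, and there we use (18) together with

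$$|\Psi-1_{y>0}|^2\le\exp(-\zeta^21_{\zeta y>0}/\varepsilon).$$

It remains to compute $L\Psi$. Since $\Psi''(s)=-s\Psi'(s)$ and $\gamma\beta^2=\kappa$,

$$S\Psi=-\varepsilon^{-1/2}\Psi'\,(\kappa\zeta+\gamma\beta p).\tag{19}$$

Moreover, $\nabla y=\mathsf e+O(C_K|\mathsf n|)$ and $(\mathsf e,\nabla\Sigma)=-\omega_K^2y+O(C_K|\mathsf n|^2)$. Therefore

$$A\zeta=\beta\big((\kappa+\gamma)p+\omega_K^2y\big)-\beta(\mathsf e,\nabla E_N-\nabla\Sigma)+O\big(C_K(|\mathsf n|^2+|v|^2)\big).$$

The first term on the right equals $\kappa\zeta+\gamma\beta p$, so it cancels against (19). This leaves

$$L\Psi=\varepsilon^{-1/2}\Psi'\,\Big[-\beta(\mathsf e,\nabla E_N-\nabla\Sigma)+O\big(C_K(|\mathsf n|^2+|v|^2)\big)\Big].$$

The factor $\chi\beta\Psi'$ does not depend on the high modes, and $|\mathsf e|_1^2\le M$. By Proposition 4.3 (iii), the first term in the bracket contributes at most $CK^{-2\alpha}\mathcal E(f_0)$ to $\|\chi L\Psi\|^2$. By Laplace's method, the second contributes at most $C_K\varepsilon\,\mathcal E(f_0)$. This proves the bound on $Lf$.

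Finally, $L^*f_0=2\chi S\Psi-Lf_0$. By (19), Laplace's method and the uniform positivity of (17), we have $\|\chi S\Psi\|^2\le C\mathcal E(f_0)$. This proves the bound on $L^*f$. □

We can now prove the main theorem. Put $\mathcal W_+=\mathcal W^{K_0}_+$ and $\iota=\iota_{K_0}$.

**Theorem 6.2** *Let $d\in\{1,2\}$ and $\gamma>0$, and suppose that Assumption 3.1 holds. There are $c,C,\varepsilon_0>0$ such that for each $\varepsilon\le\varepsilon_0$ there exist $\lambda_\varepsilon>0$ and a projection $\mathsf P_\varepsilon$ of rank one with*

$$\|T_t-\mu-e^{-\lambda_\varepsilon t}\mathsf P_\varepsilon\|_{L^2(\mu)\to L^2(\mu)}\le Ce^{-ct}\qquad\text{for all }t\ge0.\tag{20}$$

*In particular, the spectrum of the generator in $\{\operatorname{Re}z>-c\}$ consists of the simple eigenvalues $0$ and $-\lambda_\varepsilon$. With $\Lambda_\varepsilon$ given by (3),*

$$\lim_{\varepsilon\to0}\frac{\lambda_\varepsilon}{\Lambda_\varepsilon}=1,\qquad\lim_{\varepsilon\to0}\|\mathsf P_\varepsilon-\iota\otimes\iota\|=0 .$$

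*The same statements hold for $T^N_t$, uniformly in $N\ge N_0(\varepsilon)$.*

*Proof.* Apply Theorem 5.2 to the vector $f$ of Proposition 6.1. Here $\eta^2\le C\Lambda^K_\varepsilon=o(1)$. We obtain (15), with some $\lambda^N$ and $\mathsf P^N$, and

$$|\lambda^N-\mathcal E(f)|\le CK^{-\alpha}\mathcal E(f).$$

Since $\lambda^N=o(1)$, the pair $(\lambda^N,\mathsf P^N)$ is determined by (15). It therefore does not depend on $K$. The choice $K=K_0$ gives $\|\mathsf P^N-\iota\otimes\iota\|=o(1)$. For every $K\ge K_0$ we get $\lambda^N=(1+O(K^{-\alpha}))\Lambda_\varepsilon^K$ for small $\varepsilon$. Letting $K\to\infty$ last and using (16) gives $\lambda^N=(1+o(1))\Lambda_\varepsilon$. This proves the claims for $T^N_t$.

Now fix a small $\varepsilon$ and write $\mathsf P^N=\phi^N\otimes\tilde\phi^N$ with $\|\phi^N\|,\|\tilde\phi^N\|\le2$. Along a subnet, $\lambda^N$ converges to some $\lambda_\varepsilon$. Along a further subnet, $\langle\phi^N,g\rangle$ and $\langle\tilde\phi^N,g\rangle$ converge for every bounded $g$ that depends on finitely many modes. The limits are bounded functionals on $L^2(\mu)$, so they define an operator $\mathsf P_\varepsilon$ of rank at most one.

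The bound on $\mathsf P^N-\iota\otimes\iota$ passes to the limit, so $\mathsf P_\varepsilon\ne0$. By (5), so does (15), and this is (20). It shows that $e^{\lambda_\varepsilon t}(T_t-\mu)\to\mathsf P_\varepsilon$ in norm. By the semigroup property, $\mathsf P_\varepsilon$ is a projection and $T_t\mathsf P_\varepsilon=\mathsf P_\varepsilon T_t=e^{-\lambda_\varepsilon t}\mathsf P_\varepsilon$. The statement about the spectrum follows from (20). □

**Corollary 6.3** *Let $X_t=(u_t,v_t)$ be the stationary solution of (1) and $p_\varepsilon=\mu(\mathcal W_+)$. As $\varepsilon\to0$, uniformly in $t\ge0$,*

$$\|T_t-\mu\|=(1+o(1))\,e^{-\lambda_\varepsilon t},$$

$$\mathbb P(X_t\in\mathcal W_+\mid X_0\in\mathcal W_+)=p_\varepsilon+(1-p_\varepsilon)e^{-\lambda_\varepsilon t}+o(1).$$

*Proof.* The eigenvalue gives $\|T_t-\mu\|\ge e^{-\lambda_\varepsilon t}$. For the upper bound, use $\|T_t-\mu\|\le1$ if $t\le\lambda_\varepsilon^{-1/2}$, and (20) otherwise. The conditional probability equals $p_\varepsilon+(1-p_\varepsilon)\langle\iota,T_t\iota\rangle$, and $\|\iota-\mathsf P_\varepsilon\iota\|\to0$. □

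If $E(m_+)>E(m_-)$, then $p_\varepsilon\to0$. In this case the second formula is the exponential decay of the metastable state $m_+$ with Langer's rate.

**Remark 6.4** The friction is fixed here, and we make no claim for $\gamma\to0$ together with $\varepsilon$. The results concern the semigroup in $L^2(\mu)$, not hitting times from a single initial condition. The case $d=3$ is not covered.

## 7 Examples

Let $F(s)=\frac14s^4-s^2$, so that (1) becomes

$$\partial_t^2u+\gamma\partial_tu=\Delta u+u-{:}u^3{:}+\sqrt{2\gamma\varepsilon}\,\dot W .$$

Assumption 3.1 (i) holds for every $\ell$, with $m_\pm=\pm1$. Indeed, $H_{\pm1}=-\Delta+2$ and $H_0=-\Delta-1$. If $z$ is a non-constant critical point, then some $\partial_iz$ is a sign-changing element of $\ker H_z$. So $0$ is not the lowest eigenvalue of $H_z$.

**Small tori.** Let $\ell<2\pi$. The mean-zero function $\partial_iz$ satisfies $|\nabla\partial_iz|^2\le|\partial_iz|^2$, so it vanishes by the Poincaré inequality. Hence $Z=\{0\}$, $\omega=1$ and $E_*-E(m_\pm)=\ell^d/4$. For $d=1$, Theorem 6.2 and the product formulas for $\sin$ and $\sinh$ give

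$$\lambda_\varepsilon=(1+o(1))\,\frac{\sqrt{\gamma^2+4}-\gamma}{2\pi}\,\frac{\sinh(\ell/\sqrt2)}{\sin(\ell/2)}\,e^{-\ell/4\varepsilon}.$$

For $d=2$, which is the hyperbolic $\Phi^4_2$ model, it gives

$$\lambda_\varepsilon=(1+o(1))\,\frac{\sqrt{\gamma^2+4}-\gamma}{2\pi}\Bigg(\prod_{k\in\frac{2\pi}\ell\mathbb Z^2}\frac{|k|^2+2}{\big||k|^2-1\big|}\,e^{-\frac3{|k|^2+1}}\Bigg)^{1/2}e^{-\ell^2/4\varepsilon}.$$

**Long circles.** Let $d=1$ and $\ell>2\pi$. The zero solution, and the solutions with minimal period less than $\ell$, have at least three negative eigenvalues. So they do not belong to $Z$. The period of $z''=z^3-z$ is strictly monotone in the amplitude. Hence there is one solution $z$ of minimal period $\ell$ up to translation, and $\ker H_z=\mathbb Rz'$, see [5]. Thus $Z$ is the circle of its translates, which has length $\ell|z'|$, and

$$\lambda_\varepsilon=(1+o(1))\,\frac{\kappa(z)}\pi\,\frac{\ell\,|z'|}{\sqrt{2\pi\varepsilon}}\Big(\frac{\mathcal D(1)}{\mathcal D(z)}\Big)^{1/2}e^{-(E(z)-E(1))/\varepsilon}.$$

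**Two-dimensional tori of any size.** Add the term $-h(\xi)s$ to $F$, with $h$ smooth. As $h\to0$, critical points converge along subsequences to critical points for $h=0$. So Assumption 3.1 (i) persists for small $h$. The map $u\mapsto-\Delta u-u+u^3$ from $H^2$ to $L^2$ is proper and Fredholm of index zero. By the Sard–Smale theorem, all critical points are non-degenerate for an open dense set of $h$. Hence, for every $\ell$, Theorem 6.2 applies to an open dense set of small external fields. For $h=0$ and $\ell>2\pi$ it applies whenever the lowest saddles are non-degenerate up to translations, a condition that we have not verified.

## References

1. Barashkov, N., Di Gesù, G., Laarne, P.: $L^2$ convergence rates for singular stochastic wave dynamics. arXiv:2610.17815 (2026)
2. Barashkov, N., Laarne, P.: Eyring–Kramers law for the hyperbolic $\phi^4$ model. Preprint (2024)
3. Barret, F.: Sharp asymptotics of metastable transition times for one dimensional SPDEs. Ann. Inst. Henri Poincaré Probab. Stat. **51** (2015)
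4. Berglund, N., Di Gesù, G., Weber, H.: An Eyring–Kramers law for the stochastic Allen–Cahn equation in dimension two. Electron. J. Probab. **22** (2017)
5. Berglund, N., Gentz, B.: Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond. Electron. J. Probab. **18** (2013)
6. Bertram, A., Eisenhuth, B., Grothaus, M.: Hypocoercivity for infinite-dimensional non-linear degenerate stochastic differential equations with multiplicative noise. arXiv:2306.13402 (2023)
7. Bony, J.-F., Le Peutrec, D., Michel, L.: Eyring–Kramers law for Fokker–Planck type differential operators. Preprint (2022)
8. Bovier, A., Gayrard, V., Klein, M.: Metastability in reversible diffusion processes II. J. Eur. Math. Soc. **7** (2005)
9. Brooks, M., Di Gesù, G.: Sharp tunneling estimates for a double-well model in infinite dimension. J. Funct. Anal. **281** (2021)
10. Cao, Y., Lu, J., Wang, L.: On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. Arch. Ration. Mech. Anal. **247** (2023)
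11. Dolbeault, J., Mouhot, C., Schmeiser, C.: Hypocoercivity for linear kinetic equations conserving mass. Trans. Am. Math. Soc. **367** (2015)
12. Eisenhuth, B., Grothaus, M.: Hypocoercivity for non-linear infinite-dimensional degenerate stochastic differential equations. arXiv:2109.09999 (2021)
13. Fan, Z., Li, B., Lu, J.: Sharp hypocoercive convergence estimates for underdamped Langevin dynamics via the modified $L^2$ method. arXiv:2604.10068 (2026)
14. Federbush, P.: Partially alternate derivation of a result of Nelson. J. Math. Phys. **10** (1969)
15. Gross, L.: Logarithmic Sobolev inequalities. Am. J. Math. **97** (1975)
16. Grothaus, M., Stilgenbauer, P.: Hypocoercivity for Kolmogorov backward evolution equations and applications. J. Funct. Anal. **267** (2014)
17. Grunewald, N., Otto, F., Villani, C., Westdickenberg, M.G.: A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. Ann. Inst. Henri Poincaré Probab. Stat. **45** (2009)
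18. Gubinelli, M., Koch, H., Oh, T., Tolomeo, L.: Global dynamics for the two-dimensional stochastic nonlinear wave equations. Int. Math. Res. Not. (2022)
19. Helffer, B., Klein, M., Nier, F.: Quantitative analysis of metastability in reversible diffusion processes via a Witten complex approach. Mat. Contemp. **26** (2004)
20. Helffer, B., Nier, F.: Hypoelliptic Estimates and Spectral Theory for Fokker–Planck Operators and Witten Laplacians. Lecture Notes in Mathematics 1862. Springer (2005)
21. Hérau, F., Hitrik, M., Sjöstrand, J.: Tunnel effect and symmetries for Kramers–Fokker–Planck type operators. J. Inst. Math. Jussieu **10** (2011)
22. Kramers, H.A.: Brownian motion in a field of force and the diffusion model of chemical reactions. Physica **7** (1940)
23. Langer, J.S.: Statistical theory of the decay of metastable states. Ann. Phys. **54** (1969)
24. Lee, S., Ramil, M., Seo, I.: Eyring–Kramers law for the underdamped Langevin process. Preprint (2025)
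25. Menz, G., Schlichting, A.: Poincaré and logarithmic Sobolev inequalities by decomposition of the energy landscape. Ann. Probab. **42** (2014)
26. Newhall, K.A., Vanden-Eijnden, E.: Metastability of the nonlinear wave equation: insights from transition state theory. J. Nonlinear Sci. **27** (2017)
27. Normand, T.: Metastability results for a class of linear Boltzmann equations. Ann. Henri Poincaré **24** (2023)
28. Simon, B.: The $P(\phi)_2$ Euclidean (Quantum) Field Theory. Princeton University Press (1974)
29. Tolomeo, L.: Ergodicity for the hyperbolic $P(\Phi)_2$-model. arXiv:2310.02190 (2023)
30. Tsatsoulis, P., Weber, H.: Exponential loss of memory for the 2-dimensional Allen–Cahn equation with small noise. Probab. Theory Relat. Fields **177** (2020)
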